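\documentclass[a4paper,leqno,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\ppd}{ppd}
\DeclareMathOperator{\pgl}{pgl}
\def\CG{{\mathcal G}}
\def\CH{{\mathcal H}}
\def\mm{{\mathfrak m}}
\def\ra{\rightarrow}
\def\ov{\overline}
\def\epv{{$\mbox{}$\hfill$\Box$\vspace*{1.5ex}}}

\begin{document}

\title{On pure global dimension and representation type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Assume that $A$ is a finite dimensional algebra over an algebraically closed field of cardinality $\aleph_t$. We show that the pure global dimension of $A$ equals $\min\{2,t+1\}$ if $A$ is tame and representation-infinite, and equals $t+1$ if $A$ is wild. Thus, for $t\geq 2$, this dimension determines the representation type. This extends to all algebras the trichotomy found by Baer, Brune and Lenzing for hereditary algebras. Furthermore, we descend the result to perfect fields. As applications, we determine the pure global dimension of group algebras of finite groups over such fields and show that any three phantom maps over a tame selfinjective algebra compose to zero.
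\end{abstract}

\section{Introduction and main results}

Assume that $K$ is a field and $A$ is a finite dimensional $K$-algebra. An $A$-module is \textit{pure-projective} if it is a direct sum of finite dimensional modules. A \textit{pure resolution} of an $A$-module $N$ is a complex
$$\cdots\ra P_2\ra P_1\ra P_0\ra N\ra 0$$
such that all $P_k$ are pure-projective and $\Hom_A(Y,-)$ makes it exact, for any finite dimensional module $Y$. The least length of such a resolution is the \textit{pure-projective dimension} $\ppd(N)$. The \textit{pure global dimension} $\pgl(A)$ is the supremum of these numbers over all $A$-modules. We write $\max\{|K|,\aleph_0\}=\aleph_t$, and we read $t+1$ as $\infty$ if the ordinal $t$ is infinite.

There are several reasons to study $\pgl(A)$. First, it measures how far arbitrary modules are from direct sums of finite dimensional ones. Second, it determines the global dimension of the category of all additive functors on finite dimensional modules. Third, for selfinjective algebras it controls phantom maps and the representability of cohomological functors, see \cite{Be}, \cite{BG} and \cite{CKN}. Our main motivation is its relation to the representation type of $A$.

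Let us recall what is known about this relation. By results of M.~Auslander \cite{Au2} and of C.~M.~Ringel and H.~Tachikawa \cite{RT}, we have $\pgl(A)=0$ exactly when $A$ is representation-finite. L.~Gruson and C.~U.~Jensen \cite{GJ} prove that $\pgl(A)\leq t+1$, see also \cite{KS}. Assume now that $K$ is algebraically closed. D.~Baer and H.~Lenzing show in \cite{BL} that this bound is attained for several classes of wild algebras, including the hereditary ones. In contrast, D.~Baer, H.~Brune and H.~Lenzing prove in \cite{BBL} that $\pgl(A)=2$ if $A$ is representation-infinite tame hereditary and $K$ is uncountable, see also the work of F.~Okoh \cite{Ok}. Surveys can be found in \cite[Chapter 11]{JL} and \cite{HZ}. The papers \cite{BL} and \cite{BBL} initiate a homological approach to representation type, and they leave the following problem.

\begin{prob}
Does the pure global dimension separate tame from wild algebras over a sufficiently large algebraically closed field? More precisely, is $\pgl(A)\leq 2$ for every tame algebra $A$, and $\pgl(A)=t+1$ for every wild algebra $A$?
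\end{prob}

To the best of our knowledge, neither half has been known in general. The usual upper bounds come from the cardinality of $K$ or from a Krull-type dimension of a functor category. The latter is not available for tubular algebras or nondomestic string algebras, whose Krull-Gabriel dimension is undefined \cite{Ge}, \cite{Sch}. The usual lower bounds are transported from polynomial algebras, which requires more than the representation embedding given by the definition of wildness.

We answer both questions in the affirmative.

\begin{thm}
Assume that $K$ is a perfect field with algebraic closure $\ov K$, $A$ is a finite dimensional $K$-algebra and $\ov A=A\otimes_K\ov K$. Then
$$\pgl(A)=\begin{cases}0&\text{if $\ov A$ is representation-finite,}\\ \min\{2,t+1\}&\text{if $\ov A$ is tame and representation-infinite,}\\ t+1&\text{if $\ov A$ is wild.}\end{cases}$$
\end{thm}

Theorem 1.2 is deduced from two more precise results. Theorem 4.1 states that, over a tame algebra, any pure submodule of a pure-projective module has a pure filtration with factors of countable dimension. Theorem 5.4 states that the generic fibre of a suitable $n$-parameter family of indecomposable modules has pure-projective dimension $n+1$, provided $|K|\geq\aleph_n$. Note that the growth of a tame algebra plays no role in Theorem 1.2. Note also that some assumption on the size of $K$ is needed to separate the two types. Indeed, by the theorem, a wild complex algebra has pure global dimension $2$ if and only if the continuum hypothesis holds.

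Section 3 resembles the method by which G.~Pastuszak \cite{Pa} compares Krull-Gabriel dimensions along a Galois covering $F$. He lifts $F$ to functor categories by the formula $\Phi(T)=\widehat T\circ F_\bullet$, where $\widehat T$ extends $T$ to large modules and $F_\bullet$ is the pull-up. The comparison rests on three facts: $\Phi$ is exact, the push-down is dense, and a round trip turns $T$ into the direct sum of its translates. We apply the same construction to bimodules. For a tame algebra, the parametrizing bimodules together play the role of a dense push-down, and the associated functors $\Phi$ reduce purity over $A$ to purity over $K[x]$. For a Galois extension of the base field, the round trip gives the descent. We use the formula for $\Phi$ from \cite{Pa}, but none of its theorems.

Two further ingredients have classical sources. The closure argument of Section 4 is of the kind introduced by I.~Kaplansky \cite{Ka} and P.~Hill \cite{Hi}. The use of the cardinals $\aleph_0,\dots,\aleph_n$ in Section 5 goes back to K.~Kuratowski \cite{Ku} and, in homological algebra, to B.~Osofsky \cite{Os}.

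The remaining sections are arranged in the following way. Section 2 collects the facts on purity and representation type that we need. In Section 3 we introduce the functors $\Phi$ and apply them to field extensions. Sections 4 and 5 contain the upper and the lower bound, respectively. Theorem 1.2 is proved in Section 6, where we also derive homological characterizations of tameness. Section 7 deals with group algebras and selfinjective algebras.

\section{Pure resolutions and representation type}

All rings are $K$-algebras with a unit, and $K$ acts centrally on bimodules. The word \textit{algebra} is reserved for finite dimensional ones. Modules are right modules unless stated otherwise, $D=\Hom_K(-,K)$, and \textit{countable} means at most countable. For a ring $B$, we write $\Mod(B)$ for the category of all $B$-modules and $\md(B)$ for the category of finitely presented ones. We refer to \cite{JL} and \cite{Pr} for the basic facts in the next two paragraphs.

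A complex of $B$-modules is \textit{pure exact} if $-\otimes_BX$ makes it exact, for any $X\in\md(B^{\rm op})$. Equivalently, $\Hom_B(Y,-)$ makes it exact, for any $Y\in\md(B)$. A homomorphism $u$ is a \textit{pure monomorphism} if all the maps $u\otimes_BX$ are injective. A module is \textit{pure-projective} if it is a direct summand of a direct sum of finitely presented modules. A pure exact sequence $0\ra N''\ra N'\ra N\ra 0$ splits if $N$ is pure-projective. Over an algebra, the pure-projective modules are the direct sums of finite dimensional indecomposable modules. Every module has a pure resolution, and $\ppd$ and $\pgl$ are defined over any ring as in Section 1.

Let $\CH(B)$ be the category of all contravariant additive functors from $\md(B)$ to abelian groups. The functor $N\mapsto H_N=\Hom_B(-,N)$ embeds $\Mod(B)$ fully in $\CH(B)$ and commutes with direct limits. The projective objects of $\CH(B)$ are the functors $H_P$ with $P$ pure-projective. Hence $\ppd(N)$ is the projective dimension of $H_N$.

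\begin{thm}
Assume that $A$ is an algebra.
\begin{enumerate}[\rm(1)]
\item We have $\pgl(A)=0$ if and only if $A$ is representation-finite {\rm\cite{Au2}, \cite{RT}}.
\item We have $\pgl(A)\leq t+1$ {\rm\cite{GJ}}.
\item Any submodule of a direct sum of cyclic $K[x]$-modules is a direct sum of cyclic modules {\rm(Kulikov's theorem, see \cite{Ka2})}.
\end{enumerate}
\end{thm}

We say that an $A$-module $N$ is \textit{countably filtered} if there is an ascending chain $(N_\alpha)_{\alpha\leq\sigma}$ of pure submodules of $N$ such that $N_0=0$, $N_\sigma=N$, $N_\beta=\bigcup_{\alpha<\beta}N_\alpha$ for limit ordinals $\beta$, and each $N_{\alpha+1}/N_\alpha$ has countable dimension. The next lemma is standard.

\begin{lm}
If a module $N$ over an algebra $A$ is countably filtered, then $\ppd(N)\leq 1$.
\end{lm}

{\bf Proof.} A module $V$ of countable dimension is the union of a chain $V_1\subseteq V_2\subseteq\cdots$ of finite dimensional submodules. The usual presentation $0\ra\bigoplus_rV_r\ra\bigoplus_rV_r\ra V\ra 0$ of the direct limit is pure exact, so $\ppd(V)\leq 1$. The functors $H_{N_\alpha}$ form a continuous filtration of $H_N$. By purity, its factors are the functors $H_{N_{\alpha+1}/N_\alpha}$, which have projective dimension at most $1$. Auslander's lemma on continuous filtrations \cite{Au1} gives the same bound for $H_N$. \epv

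Assume that $K$ is algebraically closed. An algebra $A$ is \textit{tame} if for any $d$ there are finitely many $A$-$K[x]$-bimodules $M_i$, free of finite rank over $K[x]$, such that all but finitely many isomorphism classes of indecomposable left $A$-modules of dimension $d$ have the form $M_i\otimes_{K[x]}K[x]/(x-\lambda)$ with $\lambda\in K$. By duality, the side is irrelevant. Representation-finite algebras count as tame. The algebra $A$ is \textit{wild} if there is a $K\langle x,y\rangle$-$A$-bimodule $M$, free of finite rank over $K\langle x,y\rangle$, such that $-\otimes M$ preserves indecomposability and non-isomorphy of finite dimensional modules. By Drozd's theorem \cite{Dr}, any algebra is either tame or wild, and not both.

The following notion makes sense over any field $K$. Assume that $n\geq 1$, $0\neq f\in K[x_1,\dots,x_n]$ and $R=K[x_1,\dots,x_n][f^{-1}]$. For $\lambda\in K^n$ with $f(\lambda)\neq 0$, let $\mm_\lambda=(x_1-\lambda_1,\dots,x_n-\lambda_n)\subseteq R$. An \textit{$n$-family} for $A$ is a nonzero $R$-$A$-bimodule $M$, for some such $R$, with the following properties:
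\begin{enumerate}[\rm(1)]
\item $M$ is free of finite rank over $R$,
\item the $A$-module $M/IM$ is indecomposable whenever $I$ is an ideal such that $\mm_\lambda^r\subseteq I\subseteq\mm_\lambda$, for some $\lambda$ as above and some $r\geq 1$.
\end{enumerate}

\begin{prop}
Assume that $A$ is an algebra over an algebraically closed field.
\begin{enumerate}[\rm(1)]
\item If $A$ is wild, then it has an $n$-family, for any $n\geq 1$.
\item If $A$ is tame and representation-infinite, then it has a $1$-family.
\end{enumerate}
\end{prop}

{\bf Proof.} The $R$-modules $R/I$ in the definition are finite dimensional and indecomposable. So it suffices to find a bimodule $M$, free of finite rank over $R$, such that $-\otimes_RM$ preserves indecomposability of finite dimensional modules.

(1) Let $R=K[x_1,\dots,x_n]$. There is an $R$-$K\langle x,y\rangle$-bimodule, free of finite rank over $R$, whose tensor functor is fully faithful, see \cite[XIX.1]{SS}. We tensor it with the bimodule from the definition of wildness.

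(2) By the second Brauer-Thrall theorem \cite{Ba}, the algebra $A$ has a generic module, see \cite{CB}. W.~Crawley-Boevey shows in \cite[Section 5]{CB} that any generic module over a tame algebra has the form $K(x)\otimes_RM$, where $R=K[x][f^{-1}]$, the bimodule $M$ is free of finite rank over $R$, and $-\otimes_RM$ preserves indecomposability. \epv

\section{The functor $\Phi_M:\CG(B)\ra\CG(C)$}

Assume that $B$ is a ring. Let $\CG(B)$ be the category of all covariant additive functors from $\md(B^{\rm op})$ to abelian groups. A $B$-module $N$ defines an object $T_N=N\otimes_B-$ of $\CG(B)$. By definition, a complex of modules is pure exact if and only if the associated complex in $\CG(B)$ is exact.

Any $T\in\CG(B)$ has a unique extension $\widehat T$ to all left $B$-modules which commutes with direct limits. If $X=\varinjlim X_j$ with $X_j$ finitely presented, then $\widehat T(X)=\varinjlim T(X_j)$. Given a $B$-$C$-bimodule $M$, we imitate \cite[Section 5]{Pa} and define
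$$\Phi_M:\CG(B)\ra\CG(C),\qquad\Phi_M(T)=\widehat T\circ(M\otimes_C-).$$

We call $M$ \textit{finitary} if the $C$-module $Y\otimes_BM$ is pure-projective, for any $Y\in\md(B)$. This holds if $M$ is finitely presented over $C$. A set $\{M_i\}$ of $B$-$C$-bimodules is \textit{dense} if any $X\in\md(B^{\rm op})$ is a finite direct sum of modules of the form $M_i\otimes_CW$ with $W\in\md(C^{\rm op})$.

\begin{prop}
Assume that $B,C$ are rings and $M$ is a $B$-$C$-bimodule.
\begin{enumerate}[\rm(1)]
\item The functor $\Phi_M$ is exact and $\Phi_M(T_N)\cong T_{N\otimes_BM}$, naturally in $N$. In particular, $-\otimes_BM$ preserves pure exactness.
\item Assume that $\{M_i\}$ is a dense set of $B$-$C$-bimodules. A $B$-homomorphism $u$ is a pure monomorphism if and only if each $u\otimes_BM_i$ is a pure monomorphism of $C$-modules.
\item Assume that $M$ is finitary, $M'$ is a finitary $C$-$B$-bimodule and the bimodule $B$ is a direct summand of $M\otimes_CM'$. Then $\pgl(B)\leq\pgl(C)$.
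\end{enumerate}
\end{prop}

{\bf Proof.} (1) Direct limits are exact, so $T\mapsto\widehat T(X)$ is exact for any $X$. Tensor products commute with direct limits, so $\widehat{T_N}(X)=N\otimes_BX$. Both claims follow.

(2) By density, a functor $T$ is zero if and only if all $\Phi_{M_i}(T)$ are zero. We apply this to the kernel of $T_u$ and use (1).

(3) By (1), tensoring with a finitary bimodule sends pure resolutions to pure resolutions. Any $B$-module $N$ is a direct summand of $N\otimes_BM\otimes_CM'$, and therefore
$$\ppd(N)\leq\ppd(N\otimes_BM\otimes_CM')\leq\ppd(N\otimes_BM)\leq\pgl(C).$$
\epv

\begin{cor}
Assume that $A$ is a $K$-algebra, $L$ is an algebraic extension of $K$ and $A_L=A\otimes_KL$. Then $\pgl(A)\leq\pgl(A_L)$. Equality holds if $L$ is a finite Galois extension of $K$.
\end{cor}

{\bf Proof.} Let $M$ and $M'$ denote $A_L$, viewed as an $A$-$A_L$-bimodule and as an $A_L$-$A$-bimodule, respectively. Clearly $M$ is finitary. Any $Y\in\md(A_L)$ has the form $Y_0\otimes_{L_0}L$, where $L_0\subseteq L$ is finite over $K$ and $Y_0\in\md(A_{L_0})$. As an $A$-module, $Y$ is then a direct sum of copies of $Y_0$. Hence $M'$ is finitary. The bimodule $M\otimes_{A_L}M'$ is a direct sum of copies of $A$, so Proposition 3.1 (3) gives the inequality.

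If $L$ is finite and Galois over $K$ with group $G$, then
$$M'\otimes_AM\cong A\otimes_K(L\otimes_KL)\cong\bigoplus_{g\in G}{}^gA_L,$$
where ${}^gA_L$ is the bimodule $A_L$ twisted on one side by $g$. The summand with $g=1$ is $A_L$, so Proposition 3.1 (3) also gives the opposite inequality. \epv

\section{Pure global dimension of tame algebras}

In this section $K$ is algebraically closed. Purity has to be tested against all indecomposable finite dimensional modules, and there may be $|K|$ of them. For a tame algebra, Proposition 3.1 (2) replaces these tests by countably many tests over $K[x]$. Kulikov's theorem then allows us to control each of them by a single homomorphism.

\begin{thm}
Assume that $A$ is a tame algebra. Then any pure submodule of a pure-projective $A$-module is countably filtered. In consequence, $\pgl(A)\leq 2$.
\end{thm}

{\bf Proof.} Take the parametrizing bimodules for all dimensions $d$. Add the bimodule $X\otimes_KK[x]$ for each of the countably many indecomposable left modules $X$ which they miss. We obtain a countable dense set $\{M_i\}$ of $A$-$K[x]$-bimodules, each finitely generated over $K[x]$. In this proof we write $\otimes$ for $\otimes_A$.

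Let $N$ be a pure submodule of a pure-projective module $P_0$. Choose pure exact sequences
$$0\ra N'\ra P_1\ra N\ra 0,\qquad 0\ra N''\ra P_2\ra N'\ra 0,$$
where $P_k=\bigoplus_{j\in J_k}Y_j$ and all $Y_j$ are finite dimensional. Let $d:P_2\ra P_1$ be the composite map, so that $N$ is the cokernel of $d$. Put $d_i=d\otimes M_i$.

By Proposition 3.1 (1), the functor $-\otimes M_i$ turns the two sequences into pure exact sequences of $K[x]$-modules. Moreover, $N\otimes M_i$ embeds in $P_0\otimes M_i$ and $N'\otimes M_i$ embeds in $P_1\otimes M_i$. The modules $P_k\otimes M_i$ are direct sums of finitely generated $K[x]$-modules, hence of cyclic ones. Theorem 2.1 (3) shows that $N\otimes M_i$ and $N'\otimes M_i$ are pure-projective. Thus both sequences split after tensoring with $M_i$. Composing a retraction onto $N'\otimes M_i$ with a section of $P_2\otimes M_i\ra N'\otimes M_i$, we get a $K[x]$-homomorphism
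$$s_i:P_1\otimes M_i\ra P_2\otimes M_i\qquad\text{such that}\qquad d_is_id_i=d_i.$$

Let $J$ be the disjoint union of $J_1$ and $J_2$. For $U\subseteq J$, put $P_k(U)=\bigoplus_{j\in U\cap J_k}Y_j$. We call $U$ \textit{stable} if
$$d(P_2(U))\subseteq P_1(U)\qquad\text{and}\qquad s_i(P_1(U)\otimes M_i)\subseteq P_2(U)\otimes M_i\ \text{ for all }i.$$
These conditions can be checked on each summand $Y_j$ separately, so any union of stable sets is stable. The modules $Y_j$ and $Y_j\otimes M_i$ are finitely generated over $A$ and $K[x]$, respectively. Hence their images under $d$ and $s_i$ involve only finitely many indices. Starting from $j\in J$ and adding these indices repeatedly, for all of the countably many $i$, we obtain a countable stable set $U(j)$ containing $j$.

Assume that $U$ is stable, and let $N(U)$ be the cokernel of $d:P_2(U)\ra P_1(U)$. We claim that the induced map $u:N(U)\ra N$ is a pure monomorphism. By Proposition 3.1 (2), it suffices to show that $u\otimes X$ is injective for $X=M_i\otimes_{K[x]}W$, where $W$ is a $K[x]$-module. Let $d_X=d\otimes X$, and let $s_X:P_1\otimes X\ra P_2\otimes X$ be induced by $s_i$. An element of $\Ker(u\otimes X)$ is represented by some $y\in P_1(U)\otimes X$ such that $y=d_X(z)$, for some $z\in P_2\otimes X$. Then
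$$y=d_Xs_Xd_X(z)=d_X(s_X(y)),$$
and $s_X(y)\in P_2(U)\otimes X$ because $U$ is stable. So $y$ represents zero in $N(U)\otimes X$, which proves the claim.

Now enumerate $J=\{j_\beta\mid\beta<\sigma\}$ and put $U_\alpha=\bigcup_{\beta<\alpha}U(j_\beta)$, for $\alpha\leq\sigma$. Let $N_\alpha$ be the image of $P_1(U_\alpha)$ in $N$. These submodules form a continuous chain from $0$ to $N$, and they are pure by the claim. The module $N_{\alpha+1}/N_\alpha$ is a quotient of $P_1(U(j_\alpha))$, so it has countable dimension. Therefore $N$ is countably filtered.

Finally, any $A$-module $V$ fits into a pure exact sequence $0\ra N\ra P_0\ra V\ra 0$ with $P_0$ pure-projective. Lemma 2.2 gives $\ppd(N)\leq 1$, and thus $\ppd(V)\leq 2$. \epv

\section{Pure-projective dimension of generic fibres}

In this section $K$ is an arbitrary field, $A$ is an algebra and $M$ is an $n$-family for $A$ over $R=K[x_1,\dots,x_n][f^{-1}]$. The \textit{generic fibre} of $M$ is the $A$-module
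$$E=K(x_1,\dots,x_n)\otimes_RM.$$
We attach to each point $\lambda$ a nonzero functor $\Gamma_\lambda\in\CG(A)$ which cannot be embedded in any $T_P$ with $P$ pure-projective. Then we show that, if $K$ is large, a pure resolution of $E$ of length $n$ would produce such an embedding.

\begin{lm}
\begin{enumerate}[\rm(1)]
\item If $Y\in\md(A)$ is indecomposable, then $T_Y$ has a simple subfunctor $S_Y$ which is contained in every nonzero subfunctor of $T_Y$. Moreover, $S_Y\cong S_{Y'}$ implies $Y\cong Y'$.
\item If $P$ is pure-projective, then every nonzero subfunctor of $T_P$ has a simple subfunctor.
\end{enumerate}
\end{lm}

{\bf Proof.} (1) We have $D(Y\otimes_AX)\cong\Hom_{A^{\rm op}}(X,DY)$, and these spaces are finite dimensional. Taking annihilators gives an order-reversing bijection between the subfunctors of $T_Y$ and those of $\Hom(-,DY)$. Every proper subfunctor of the latter is contained in $\rad(-,DY)$. Let $S_Y$ be the annihilator of $\rad(-,DY)$. For indecomposable $X$ we have $S_Y(X)\neq 0$ if and only if $X\cong DY$, so $S_Y$ determines $Y$.

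(2) Write $P=\bigoplus_jY_j$ with $Y_j$ indecomposable and finite dimensional. A direct sum of essential subfunctors is essential. Hence the semisimple functor $\bigoplus_jS_{Y_j}$ is essential in $T_P$. \epv

Assume that $\lambda\in K^n$ and $f(\lambda)\neq 0$. For any $X\in\md(A^{\rm op})$, the $R$-module $M\otimes_AX$ is finitely generated. We define a subfunctor $\Gamma_\lambda$ of $T_M$ by
$$\Gamma_\lambda(X)=\{z\in M\otimes_AX\mid\mm_\lambda z=0\}.$$

\begin{lm}
The functor $\Gamma_\lambda$ is nonzero and has no simple subfunctor.
\end{lm}

{\bf Proof.} Put $\mm=\mm_\lambda$. We use twice the following consequence of the Artin-Rees lemma: if $V$ is a submodule of a finitely generated $R$-module $Z$ and $\mm V=0$, then $V\cap\mm^rZ=0$ for all large $r$.

Let $X=D(M/\mm M)$ and $Z=M\otimes_AX$. Suppose that $\Gamma_\lambda(X)=0$. Then the maximal ideal $\mm$ is not an associated prime of $Z$. By prime avoidance, some $g\in\mm$ acts injectively on $Z$. So multiplication by $g$ induces an injective map $Z/\mm Z\ra Z/g\mm Z$, whose image is annihilated by $\mm$. It follows that the induced map $Z/\mm Z\ra Z/IZ$ is injective, where $I=g\mm+\mm^r$ and $r$ is large. This map equals $u\otimes_AX$, where
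$$u:M/\mm M\ra M/IM$$
is induced by multiplication by $g$. Applying $D$, we see that
$$\Hom_A(u,M/\mm M):\Hom_A(M/IM,M/\mm M)\ra\Hom_A(M/\mm M,M/\mm M)$$
is surjective. Hence $u$ is a split monomorphism. Its image is nonzero and lies in the proper submodule $\mm M/IM$. This contradicts the indecomposability of $M/IM$, and so $\Gamma_\lambda\neq 0$.

Suppose that $S$ is a simple subfunctor of $\Gamma_\lambda$, and choose $X$ with $S(X)\neq 0$. For all large $r$ we have $\Gamma_\lambda(X)\cap\mm^r(M\otimes_AX)=0$. Then the composite $S\ra T_M\ra T_{M/\mm^rM}$ is nonzero, hence a monomorphism. The modules $M/\mm^rM$ are indecomposable, so Lemma 5.1 (1) implies that they are isomorphic to each other for all large $r$. This is impossible, because $n\geq 1$ and hence their dimensions are unbounded. \epv

Fix a pure resolution $P_\bullet\ra E$. We denote its differentials and its augmentation by $d$. Write $P_k=\bigoplus_{j\in J_k}Y_j$ with $Y_j$ finite dimensional, and let $\Omega$ be the disjoint union of $K$ and all the sets $J_k$. For $C\subseteq\Omega$, put $P_k(C)=\bigoplus_{j\in C\cap J_k}Y_j$. The \textit{support} of a homomorphism from a finite dimensional module to $P_k$ is the finite set of indices of its nonzero components. For a subfield $L\subseteq K$, put
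$$\Sigma_L=L[x_1,\dots,x_n]\setminus\{0\},\qquad E_L=\Sigma_L^{-1}M\subseteq E.$$

The module $M$ has countable dimension, so it is the union of a chain of finite dimensional $A$-submodules $M_r$, $r\geq 1$. We fix the following data. The maps in (ii) and (iii) exist by pure exactness.
\begin{enumerate}[\rm(i)]
\item For $j\in J_0$, a polynomial $s_j\in\Sigma_K$ such that $d(Y_j)\subseteq s_j^{-1}M$.
\item For $k\geq 0$ and a finite set $F\subseteq J_k$, a homomorphism $a_F:P_k(F)\cap\Ker d\ra P_{k+1}$ such that $da_F$ is the inclusion.
\item For $s\in\Sigma_K$ and $r\geq 1$, a homomorphism $b_{s,r}:s^{-1}M_r\ra P_0$ such that $db_{s,r}$ is the inclusion.
\end{enumerate}
We call a subset $C\subseteq\Omega$ \textit{closed} if it satisfies the following conditions:
\begin{enumerate}[\rm(a)]
\item $L=C\cap K$ is a subfield which is algebraically closed in $K$ and contains the coefficients of $f$,
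\item $C$ contains the coefficients of $s_j$ for $j\in C\cap J_0$, and the support of $d|_{Y_j}$ for $j\in C\cap J_k$, $k\geq 1$,
\item $C$ contains the support of $a_F$, for any finite $F\subseteq C\cap J_k$, $k\geq 0$,
\item $C$ contains the support of $b_{s,r}$, for any $s\in\Sigma_L$ and $r\geq 1$.
\end{enumerate}

\begin{lm}
\begin{enumerate}[\rm(1)]
\item Intersections of closed sets are closed. The least closed set $\langle U\rangle$ containing a set $U\subseteq\Omega$ has cardinality at most $|U|+\aleph_0$.
\item If $C$ is closed and $L=C\cap K$, then $P_\bullet(C)$ is a pure resolution of $E_L$.
\end{enumerate}
\end{lm}

{\bf Proof.} (1) The conditions (a)--(d) amount to the requirement that, together with each of its finite subsets, $C$ contains a certain countable set determined by that subset. Both claims follow from this.

(2) By (b), $P_\bullet(C)$ is a subcomplex and $d(P_0(C))\subseteq E_L$. Let $Y\in\md(A)$. The image of a homomorphism $Y\ra E_L$ lies in some $s^{-1}M_r$ with $s\in\Sigma_L$. By (d), the homomorphism lifts to $P_0(C)$. The image of a homomorphism $Y\ra P_k(C)$ annihilated by $d$ lies in $P_k(F)\cap\Ker d$, for some finite $F\subseteq C\cap J_k$. By (c), the homomorphism lifts to $P_{k+1}(C)$. Hence $\Hom_A(Y,-)$ makes the augmented complex exact. \epv

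We can now prove the main result of the section.

\begin{thm}
Assume that $M$ is an $n$-family for an algebra $A$ over a field $K$ with $|K|\geq\aleph_n$. Then the generic fibre $E$ of $M$ satisfies $\ppd(E)=n+1$.
\end{thm}

{\bf Proof.} The flat $R$-module $K(x_1,\dots,x_n)$ has a projective resolution of length at most $n$, and this resolution is pure exact. Tensoring with $M$ gives a pure exact resolution of $E$ of the same length. Its terms are direct summands of direct sums of copies of $M$, and $\ppd(M)\leq 1$ by Lemma 2.2. Hence $\ppd(E)\leq n+1$.

Suppose that $\ppd(E)\leq n$. We apply the above constructions to a pure resolution with $P_k=0$ for $k>n$.

First we choose a point $\lambda$. Take subsets $K_0\subseteq K_1\subseteq\dots\subseteq K_n$ of $K$ with $|K_i|=\aleph_i$. By Lemma 5.3 (1) we can choose, successively for $i=n,n-1,\dots,1$, elements
$$\lambda_i\in K_i\setminus\langle K_{i-1}\cup\{\lambda_{i+1},\dots,\lambda_n\}\rangle.$$
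Put $C^i=\langle\{\lambda_l\mid l\neq i\}\rangle$. Since $\lambda_l\in K_{i-1}$ for $l<i$, we have $\lambda_i\notin C^i$. For a subset $S$ of $[n]=\{1,\dots,n\}$, define
$$C_S=\bigcap_{i\notin S}C^i,\qquad L_S=C_S\cap K,\qquad\Sigma_S=\Sigma_{L_S},\qquad E_S=E_{L_S},$$
where $C_{[n]}=\Omega$. The sets $C_S$ are closed and increase with $S$, and $\lambda_i\in L_{\{i\}}$.

The field $C^i\cap K$ is algebraically closed in $K$. It contains $L_\emptyset$ and all $\lambda_l$ with $l\neq i$, but it does not contain $\lambda_i$. As this holds for every $i$, the elements $\lambda_1,\dots,\lambda_n$ are algebraically independent over $L_\emptyset$. In other words, no polynomial in $\Sigma_\emptyset$ vanishes at $\lambda=(\lambda_1,\dots,\lambda_n)$. In particular, $f(\lambda)\neq 0$.

Consider the functor
$$T=\Ker\Bigl(T_{E_\emptyset}\ra\bigoplus_{i=1}^nT_{E_{\{i\}}}\Bigr),$$
where the map is induced by the inclusions. We have $T_{E_S}(X)=\Sigma_S^{-1}(M\otimes_AX)$. A polynomial $s\in\Sigma_\emptyset$ acts on $\Gamma_\lambda(X)$ as the nonzero scalar $s(\lambda)$, so $\Gamma_\lambda$ embeds in $T_{E_\emptyset}$. On the other hand, $x_i-\lambda_i$ belongs to $\Sigma_{\{i\}}$ and annihilates $\Gamma_\lambda(X)$, so $\Gamma_\lambda$ maps to zero in $T_{E_{\{i\}}}$. Therefore $\Gamma_\lambda$ embeds in $T$.

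It remains to embed $T$ in $T_P$ for a pure-projective module $P$. Form the double complex
$$W_{p,k}=\bigoplus_{|S|=n-p}P_k(C_S),\qquad 0\leq p,k\leq n.$$
In the direction of $k$ its differential is $d$. In the direction of $p$ it is the sum of the inclusions $P_k(C_S)\subseteq P_k(C_{S\cup\{i\}})$, $i\notin S$, taken with the signs $(-1)^{|\{l\in S\,\mid\,l<i\}|}$. We compute the $n$-th homology $H\in\CG(A)$ of the total complex of $(T_{W_{p,k}})$ in two ways.

Take homology in the direction of $k$ first. By Lemma 5.3 (2), it is concentrated in $k=0$, where it forms the complex
$$0\ra T_{E_\emptyset}\ra\bigoplus_{|S|=1}T_{E_S}\ra\cdots\ra T_{E_{[n]}}\ra 0$$
with $T_{E_\emptyset}$ in degree $n$. Hence $H\cong T$.

Now take homology in the direction of $p$ first. For $j\in J_k$, put $S_j=\{i\mid j\notin C^i\}$. Then $j\in C_S$ if and only if $S_j\subseteq S$. So $W_{\bullet,k}$ is the direct sum over $j\in J_k$ of complexes $Y_j\otimes_KV_j$, where $V_j$ has a basis indexed by the sets between $S_j$ and $[n]$. The complex $V_j$ is isomorphic to a tensor product of $n-|S_j|$ copies of $K\stackrel{1}{\ra}K$. It is therefore contractible unless $S_j=[n]$, in which case it is $K$ placed in degree $p=0$. Thus the homology is concentrated in $p=0$, where it forms the complex $T_{Q_\bullet}$ with
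$$Q_\bullet=P_\bullet\Big/\sum_{i=1}^nP_\bullet(C^i),\qquad Q_k\cong\bigoplus_{j\in J_k,\ S_j=[n]}Y_j.$$
Since $Q_{n+1}=0$, we get $H\cong\Ker(T_{Q_n}\ra T_{Q_{n-1}})$.

Consequently, $\Gamma_\lambda$ embeds in $T_{Q_n}$, and $Q_n$ is pure-projective. This contradicts Lemma 5.1 (2) and Lemma 5.2. \epv

\section{Pure global dimension over perfect fields}

We now combine the two bounds with the descent from Section 3.

\medskip

{\bf Proof of Theorem 1.2.} Corollary 3.2 gives $\pgl(A)\leq\pgl(\ov A)$. Hence $\pgl(A)=0$ if $\ov A$ is representation-finite, by Theorem 2.1 (1), and $\pgl(A)\leq 2$ if $\ov A$ is tame, by Theorem 4.1. Together with Theorem 2.1 (2), this proves all the upper bounds.

Assume that $\ov A$ has an $n$-family $M$ over $\ov K[x_1,\dots,x_n][f^{-1}]$. We claim that $\pgl(A)\geq 1$, and that $\pgl(A)\geq n+1$ if $t\geq n$.

Fix a basis of the free module $M$. The action of a $K$-basis of $A$ is then given by finitely many matrices. Since $K$ is perfect, these matrices and the polynomial $f$ are defined over a finite Galois extension $L\subseteq\ov K$ of $K$. Enlarging $L$, we may assume that $f$ does not vanish at some point $\mu\in L^n$. The matrices define an $L[x_1,\dots,x_n][f^{-1}]$-$A_L$-bimodule $M'$ such that $M'\otimes_L\ov K\cong M$. If $\lambda\in L^n$, $f(\lambda)\neq 0$ and $\mm_\lambda^r\subseteq I\subseteq\mm_\lambda$, then $(M'/IM')\otimes_L\ov K\cong M/IM$ is indecomposable, and hence so is $M'/IM'$. Thus $M'$ is an $n$-family for the $L$-algebra $A_L$.

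The modules $M'/\mm_\mu^rM'$ show that $A_L$ is representation-infinite, so $\pgl(A_L)\geq 1$. If $t\geq n$, then $|L|\geq\aleph_n$ and Theorem 5.4 gives $\pgl(A_L)\geq n+1$. Since $\pgl(A)=\pgl(A_L)$ by Corollary 3.2, the claim follows.

If $\ov A$ is tame and representation-infinite, Proposition 2.3 (2) allows us to apply the claim with $n=1$. This gives $\pgl(A)\geq\min\{2,t+1\}$. If $\ov A$ is wild, Proposition 2.3 (1) allows us to apply it with every $n\geq 1$. This gives $\pgl(A)\geq t+1$ for finite $t$, and $\pgl(A)=\infty$ for infinite $t$. \epv

\begin{cor}
Assume that $A$ is an algebra over an algebraically closed field $K$ with $|K|\geq\aleph_2$. Then the following statements are equivalent.
\begin{enumerate}[\rm(1)]
\item The algebra $A$ is tame.
\item Every pure submodule of a direct sum of finite dimensional $A$-modules is countably filtered.
\item We have $\pgl(A)\leq 2$.
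\item The functor category $\CH(A)$ has global dimension at most $4$.
\end{enumerate}
If $|K|\geq\aleph_\omega$, they are also equivalent to the finiteness of $\pgl(A)$.
\end{cor}

{\bf Proof.} Theorem 4.1 shows that (1) implies (2), and Lemma 2.2 shows that (2) implies (3). If $A$ is not tame, then it is wild and $\pgl(A)=t+1\geq 3$. This proves that (3) implies (1), as well as the last statement.

For (4), we recall the well-known comparison of the two dimensions. Any object of $\CH(A)$ is the cokernel of a map $H_{P_1}\ra H_{P_0}$ with $P_0,P_1$ pure-projective, and the kernel of this map has the form $H_N$. So the global dimension of $\CH(A)$ is at most $\pgl(A)+2$. Conversely, any module $N$ has an injective copresentation $0\ra N\ra I_0\ra I_1$, and injective $A$-modules are pure-projective. If $\ppd(N)\geq 1$, then the cokernel of $H_{I_0}\ra H_{I_1}$ has projective dimension $\ppd(N)+2$. Hence (3) and (4) are equivalent. \epv

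\section{Group algebras and selfinjective algebras}

Purity for modules over group algebras is studied by D.~Benson and G.~Gnacadja in \cite{BG}. Theorem 1.2 gives the pure global dimension of these algebras over all uncountable perfect fields. We count the Klein four-group as dihedral.

\begin{cor}
Assume that $K$ is an uncountable perfect field of characteristic $p>0$ and $G$ is a finite group with a Sylow $p$-subgroup $P$.
\begin{enumerate}[\rm(1)]
\item If $P$ is cyclic, then $\pgl(KG)=0$.
\item If $p=2$ and $P$ is dihedral, semidihedral or generalized quaternion, then $\pgl(KG)=2$.
\item In all other cases, $\pgl(KG)=t+1$.
\end{enumerate}
\end{cor}

{\bf Proof.} In these three cases $\ov KG$ is representation-finite, tame and representation-infinite, and wild, respectively, see \cite{BD}. So Theorem 1.2 applies. \epv

Assume that $A$ is a selfinjective algebra. The stable category $\underline{\Mod}(A)$ is a compactly generated triangulated category, and $\underline{\md}(A)$ is its subcategory of compact objects. We denote the suspension by $[1]$. A morphism $N\ra N'$ in $\underline{\Mod}(A)$ is a \textit{phantom map} if its composite with every morphism from a finite dimensional module to $N$ is zero. We write $\underline H_N$ for the restriction of $\underline{\Hom}_A(-,N)$ to $\underline{\md}(A)$.

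We use the following result of A.~Beligiannis \cite[Section 11]{Be}, see also \cite[Section 1]{CKN}. If all the functors $\underline H_N$ have projective dimension at most $2$, then every cohomological functor from $\underline{\md}(A)^{\rm op}$ to abelian groups is isomorphic to one of them.

\begin{cor}
Assume that $K$ is an arbitrary field and $A$ is a selfinjective $K$-algebra such that $\ov A$ is tame.
\begin{enumerate}[\rm(1)]
\item The composite of any three phantom maps in $\underline{\Mod}(A)$ is zero.
\item Every cohomological functor from $\underline{\md}(A)^{\rm op}$ to abelian groups is isomorphic to $\underline H_N$, for some $A$-module $N$.
\end{enumerate}
\end{cor}

{\bf Proof.} Corollary 3.2 and Theorem 4.1 give $\pgl(A)\leq 2$. So any module $N$ admits pure exact sequences
$$0\ra N_1\ra P_0\ra N\ra 0,\qquad 0\ra P_2\ra P_1\ra N_1\ra 0$$
with $P_0,P_1,P_2$ pure-projective. They induce triangles in $\underline{\Mod}(A)$.

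(1) A phantom map annihilates every morphism from a shift of a pure-projective module. Let $\varphi_3\varphi_2\varphi_1$ be a composite of phantom maps starting at $N$. The first triangle shows that $\varphi_1$ factors through a morphism $\psi$ defined on $N_1[1]$. The second triangle shows that $\varphi_2\psi$ factors through $P_2[2]$. Hence $\varphi_3\varphi_2\psi=0$, and so $\varphi_3\varphi_2\varphi_1=0$.

(2) By purity, the maps $\underline H_{P_0}\ra\underline H_N$ and $\underline H_{P_1}\ra\underline H_{N_1}$ are epimorphisms. The long exact sequences of the two triangles therefore break into short exact sequences, which give a projective resolution
$$0\ra\underline H_{P_2}\ra\underline H_{P_1}\ra\underline H_{P_0}\ra\underline H_N\ra 0.$$
It remains to apply the result quoted above. \epv

\begin{thebibliography}{99}

\bibitem{Au1} M. Auslander, On the dimension of modules and algebras III. Global dimension, \textit{Nagoya Math. J.} 9 (1955), 67--77.

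\bibitem{Au2} M. Auslander, Large modules over Artin algebras, in: \textit{Algebra, Topology, and Category Theory}, Academic Press, 1976, 1--17.

\bibitem{BBL} D. Baer, H. Brune and H. Lenzing, A homological approach to representations of algebras II: tame hereditary algebras, \textit{J. Pure Appl. Algebra} 26 (1982), 141--153.

\bibitem{BL} D. Baer and H. Lenzing, A homological approach to representations of algebras I: the wild case, \textit{J. Pure Appl. Algebra} 24 (1982), 227--233.

\bibitem{Ba} R. Bautista, On algebras of strongly unbounded representation type, \textit{Comment. Math. Helv.} 60 (1985), 392--399.

\bibitem{Be} A. Beligiannis, Relative homological algebra and purity in triangulated categories, \textit{J. Algebra} 227 (2000), 268--361.

\bibitem{BG} D. J. Benson and G. Ph. Gnacadja, Phantom maps and purity in modular representation theory I, \textit{Fund. Math.} 161 (1999), 37--91.

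\bibitem{BD} V. M. Bondarenko and Yu. A. Drozd, The representation type of finite groups, \textit{Zap. Nauchn. Sem. LOMI} 71 (1977), 24--41.

\bibitem{CKN} J. D. Christensen, B. Keller and A. Neeman, Failure of Brown representability in derived categories, \textit{Topology} 40 (2001), 1339--1361.

\bibitem{CB} W. Crawley-Boevey, Tame algebras and generic modules, \textit{Proc. London Math. Soc.} 63 (1991), 241--265.

\bibitem{Dr} Yu. A. Drozd, Tame and wild matrix problems, in: \textit{Representation Theory II}, Lecture Notes in Math. 832, Springer, 1980, 242--258.

\bibitem{Ge} W. Geigle, Krull dimension and Artin algebras, in: \textit{Representation Theory I}, Lecture Notes in Math. 1177, Springer, 1986, 135--155.

\bibitem{GJ} L. Gruson and C. U. Jensen, Dimensions cohomologiques reli\'ees aux foncteurs $\varprojlim^{(i)}$, in: Lecture Notes in Math. 867, Springer, 1981, 234--294.

\bibitem{Hi} P. Hill, The third axiom of countability for abelian groups, \textit{Proc. Amer. Math. Soc.} 82 (1981), 347--350.

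\bibitem{HZ} B. Huisgen-Zimmermann, Purity, algebraic compactness, direct sum decompositions, and representation type, in: \textit{Infinite Length Modules}, Birkh\"auser, 2000, 331--367.

\bibitem{JL} C. U. Jensen and H. Lenzing, \textit{Model Theoretic Algebra}, Gordon and Breach, 1989.

\bibitem{Ka} I. Kaplansky, Projective modules, \textit{Ann. of Math.} 68 (1958), 372--377.

\bibitem{Ka2} I. Kaplansky, \textit{Infinite Abelian Groups}, revised edition, University of Michigan Press, 1969.

\bibitem{KS} R. Kie{\l}pi\'nski and D. Simson, On pure homological dimension, \textit{Bull. Acad. Polon. Sci.} 23 (1975), 1--6.

\bibitem{Ku} K. Kuratowski, Sur une caract\'erisation des alephs, \textit{Fund. Math.} 38 (1951), 14--17.

\bibitem{Ok} F. Okoh, Hereditary algebras that are not pure-hereditary, in: \textit{Representation Theory II}, Lecture Notes in Math. 832, Springer, 1980, 432--437.

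\bibitem{Os} B. L. Osofsky, Homological dimension and the continuum hypothesis, \textit{Trans. Amer. Math. Soc.} 132 (1968), 217--230.

\bibitem{Pa} G. Pastuszak, On Krull-Gabriel dimension and Galois coverings, \textit{Adv. Math.} 349 (2019), 959--991.

\bibitem{Pr} M. Prest, \textit{Purity, Spectra and Localisation}, Cambridge University Press, 2009.

\bibitem{RT} C. M. Ringel and H. Tachikawa, QF-3 rings, \textit{J. Reine Angew. Math.} 272 (1975), 49--72.

\bibitem{Sch} J. Schr\"oer, On the Krull-Gabriel dimension of an algebra, \textit{Math. Z.} 233 (2000), 287--303.

\bibitem{SS} D. Simson and A. Skowro\'nski, \textit{Elements of the Representation Theory of Associative Algebras}, Vol. 3, Cambridge University Press, 2007.

\end{thebibliography}
\end{document}
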